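\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\gro}[2]{\langle #1,#2\rangle}
\newcommand{\wt}{\operatorname{w}}
\newcommand{\osc}{\operatorname{osc}}

\title{Ergodicity of the double boundary without contracting elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We develop a Patterson--Sullivan theory for an arbitrary proper action of an acylindrically hyperbolic group on an arbitrary metric space, with finite critical exponent $\omega$. The orbit growth is always $O(e^{\omega R})$. Either it is $o(e^{\omega R})$, or there is a unique Patterson--Sullivan class at infinity and this class is doubly ergodic, even with isometric coefficients. The second conclusion holds under a weaker recurrence condition, which amounts to the divergence of the Poincar\'e series when there is a contracting element. In general, divergence is not enough. We also treat cocompact actions of arbitrary groups on geodesic spaces: if the Poincar\'e series has at most a simple pole, then the Bowen--Margulis current has a conservative ergodic component of positive measure.
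\end{abstract}

\noindent{\footnotesize\textbf{Primary MSC Classification:} 20F65, 20F67, 37A40, 37D40.}

\tableofcontents

\section{Introduction}

\subsection{Background}
Let $G$ be a group acting by isometries on a metric space $X$. Fix $o\in X$ and write
\[
|g|=d(o,go),\qquad N(R)=\#\{g\in G : |g|\le R\},\qquad \mathcal P_G(s)=\sum_{g\in G}e^{-s|g|}.
\]
The action is \emph{proper} if $N(R)$ is always finite. The critical exponent of $\mathcal P_G$ is denoted by $\omega$ and is assumed to be finite. The action is \emph{divergent} if $\mathcal P_G(\omega)=\infty$.

In negative curvature, divergence forces the Patterson--Sullivan measure to be unique and its square to be ergodic. This is the difficult half of the Hopf--Tsuji--Sullivan dichotomy \cite{Sul,Rob}; ergodicity of the square is equivalent to that of the geodesic flow. Coulon \cite{Cou2} proved the dichotomy for proper geodesic spaces on which $G$ has a contracting element, building on the conformal densities of \cite{Cou1,Yan}. Other frameworks, designed for higher rank, are due to Blayac--Canary--Zhang--Zimmer \cite{BCZZ} and Kim--Zimmer \cite{KZ}. All these theories rest on Sullivan's Shadow Lemma, that is, on a form of hyperbolicity of the metric used for counting.

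\subsection{Acylindrically hyperbolic groups}
Let $G$ act on a hyperbolic space $Y$ with base point $y_0$, and put $\|g\|=d(y_0,gy_0)$. A loxodromic element $h$ is \emph{WPD} if for every $t$ there is $n$ such that
\[
\{g\in G: \|g\|\le t,\ \|h^{-n}gh^n\|\le t\}
\]
is finite \cite{BF}. The groups that are not virtually cyclic and admit such an action are the acylindrically hyperbolic groups \cite{Osi}.

This is a property of $G$ alone, and it says very little about a prescribed metric. For instance, a pseudo-Anosov element need not be contracting in a Cayley graph of the mapping class group \cite{RV}. For word metrics, Ding and Yang \cite{DY} recently obtained growth tightness and exponential genericity, and they point out that purely exponential growth is not known. Here the metric is completely arbitrary. The space $X$ need not be geodesic or locally compact, the action need not be cobounded, and no relation between $X$ and $Y$ is assumed.

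\subsection{Main results}

\paragraph{Subconformal measures.}
A non-zero finite Borel measure $\nu$ on a $G$-space is \emph{$s$-subconformal} if
\[
\nu(gB)\ge e^{-s|g|}\nu(B)\qquad\text{for all } g\in G \text{ and all Borel sets } B.
\]
We omit $s$ when $s=\omega$. Every equivariant image of an invariant $\omega$-conformal density is subconformal. So is every limit of Patterson's measures, in any compactification of the orbit.

\paragraph{Recurrent actions.}
Let $\gro{g}{g'}$ be the Gromov product of $gy_0$ and $g'y_0$ at $y_0$. A set $A\subset G$ is \emph{$r$-separated} if
\[
\gro g{g'}<\min\{\|g\|,\|g'\|\}-r\qquad\text{for all distinct } g,g'\in A.
\]
It is \emph{$r$-Schottky} if $A$ and $A^{-1}$ are $r$-separated. Its \emph{weight} is $\wt(A)=\sum_{g\in A}e^{-\omega|g|}$.

\begin{defi}\label{def:rec}
The action of $G$ on $X$ is \emph{recurrent} (relative to $Y$) if for every $r$ there are $\kappa>0$ and finite $r$-Schottky sets $A_k$ such that $\wt(A_k)\ge\kappa$ and $\min_{g\in A_k}\|g\|\to\infty$.
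\end{defi}

\paragraph{The dichotomy.}
A non-singular action is \emph{metrically ergodic} if every equivariant measurable map to a separable metric space, on which $G$ acts by isometries, is essentially constant. This implies ergodicity.

\begin{theo}\label{thm:main}
Let $G$ act properly by isometries on a metric space $X$, with finite critical exponent $\omega$. Assume that $G$ is not virtually cyclic and acts on a separable geodesic hyperbolic space $Y$ with a WPD element. Then there is $C$ such that
\[
N(R)\le Ce^{\omega R}\qquad\text{for all } R\ge0.
\]
Moreover the following holds.
\begin{itemize}
\item \emph{\bfseries Transient case.} If the action is not recurrent, then $N(R)=o(e^{\omega R})$.
\item \emph{\bfseries Recurrent case.} If the action is recurrent, then:
\begin{enumerate}
\item[(r1)] it is divergent;
\item[(r2)] the boundary $\partial Y$ carries a subconformal measure $\nu$, which is non-atomic, ergodic and unique up to equivalence;
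\item[(r3)] the diagonal action of $G$ on $(\partial Y\times\partial Y,\nu\otimes\nu)$ is conservative and metrically ergodic.
\end{enumerate}
\end{itemize}
\end{theo}

The theorem applies, for example, to any subgroup of a mapping class group containing two independent pseudo-Anosov elements, with the restriction of any word metric. There $Y$ is the curve graph. It also applies to any non-abelian free discrete subgroup of a semisimple Lie group, acting on the symmetric space. So the polynomial factor that appears in the growth of higher rank lattices never appears for such a subgroup, whether it is Anosov or not.

The next statement locates recurrence with respect to divergence.

\begin{theo}\label{thm:compare}
\begin{enumerate}
\item Suppose that $X$ is geodesic and that $G$ acts properly, is not virtually cyclic and has a contracting element. Let $Y$ be the associated quasi-tree of Bestvina--Bromberg--Fujiwara. Then the action is recurrent if and only if it is divergent.
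\item The group $\Z/3*\Z/3$ has a proper divergent action for which its Gromov boundary carries two mutually singular subconformal measures.
\end{enumerate}
\end{theo}

By (1), Theorem~\ref{thm:main} contains a version of Coulon's double ergodicity theorem, with $\partial Y$ in place of the reduced horoboundary, and with coefficients. By (2), Theorem~\ref{thm:main} is false with divergence in place of recurrence.

For a proper cocompact action on a geodesic space, submultiplicativity gives $N(R)\ge ce^{\omega R}$. This yields the following special case.

\begin{coro}\label{cor:cocompact}
Every proper cocompact action of an acylindrically hyperbolic group on a geodesic space has purely exponential growth and satisfies \emph{(r1)--(r3)}.
\end{coro}

\paragraph{Arbitrary groups.}
For cocompact actions one can go further and give up hyperbolicity altogether. We use the notations of \cite{Cou2}, which are recalled in Section~\ref{sec:arbitrary}.

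\begin{theo}\label{thm:arbitrary}
Let $G$ be an infinite group acting properly and cocompactly by isometries on a proper geodesic space $X$. Assume that
\[
\liminf_{s\downarrow\omega}\ (s-\omega)\mathcal P_G(s)<\infty.
\]
Then Patterson's construction gives an $\omega$-conformal density on the horoboundary $\partial X$ whose Bowen--Margulis current $\mu$ has the following property. There is a $G$-invariant Borel set $E\subset\partial^2X$ with $\mu(E)>0$ such that the action of $G$ is conservative on $(E,\mathfrak B\otimes\mathfrak B,\mu)$ and ergodic on $(E,\mathfrak B^+\otimes\mathfrak B^+,\mu)$.
\end{theo}

The hypothesis holds whenever $N(R)=O(e^{\omega R})$. It thus covers all acylindrically hyperbolic groups, by Theorem~\ref{thm:main}. It also covers some amenable groups, such as the lamplighter group $\Z/2\wr\Z$ with its usual generators. For asymptotically harmonic manifolds, purely exponential growth was already known to imply rank one behavior \cite{Zim,KP}.

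\begin{rema}
These results have three limitations. In the recurrent case we do not construct an invariant current, and ergodicity is proved on $\partial Y$, not on the horoboundary of $X$. In the transient case we do not claim that ergodicity fails. In Theorem~\ref{thm:arbitrary} we do not claim that $E$ has full measure.
\end{rema}

\subsection{Strategy}
The triangle inequality in $X$ gives the lower bound of the Shadow Lemma for shadows taken in $Y$. The upper bound is false in general, and we never use it. The lower bound alone shows that separated sets have bounded weight. This is Kraft's inequality from coding theory; estimates of this kind are familiar in the study of growth tightness \cite{AL,DY}.

The main geometric step is that \emph{every} finite subset of $G$ contains a definite proportion of elements which become Schottky after multiplication by two bounded elements. In a tree, this comes from the fact that there are more leaves than branch points. As $Y$ is neither a tree nor locally compact, we count branch points through packing numbers. The statement is reminiscent of a lemma of Benjamini--Schramm \cite{BS}, but needs no doubling assumption.

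\paragraph{Replacing the Hopf argument.}
We have neither a flow nor an invariant measure. Instead, a Schottky set $A$ provides two families of copies of $\nu$ that fit inside $\nu$, indexed by $A$ and by $A^{-1}$. Lusin's theorem, applied to the second family, shows that an invariant function hardly depends on its first variable. The first family shows that this happens on a set of definite measure. The closest relatives of this argument are the proofs of double ergodicity by Kaimanovich for Poisson boundaries \cite{Kai} and by Bader--Furman for hyperbolic groups \cite{BaF}.

Theorem~\ref{thm:arbitrary} is independent of the rest. Its proof starts from a measure of maximal entropy, and shows that a simple pole bounds the information shared by the past and the future of a geodesic.

\section{Groups with a WPD element}\label{sec:wpd}

Until Section~\ref{sec:arbitrary}, the assumptions are those of Theorem~\ref{thm:main}, and $h$ is a WPD element.

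\paragraph{Notations and vocabulary.}
We write $g$ for the point $gy_0$. The Gromov product in $Y$ at a point $v\in G$ is $\gro xy_v$, and we omit $v$ if $v=1$. It extends to an equivariant Borel function on $Y\cup\partial Y$. We fix a visual metric on $\partial Y$; it is complete and separable.

We also need a compact space. Let $\bar G\subset\R^G$ be the closure of the set of functions $x\mapsto\|x^{-1}g\|-\|g\|$, for $g\in G$. It is a compact metrizable $G$-space, and we regard elements of $G$ as points of $\bar G$. For $v,x\in G$, the product
\[
\gro xz_v=\tfrac12\left[\|v^{-1}x\|+z(v)-z(x)\right]
\]
is continuous in $z\in\bar G$. Below, $Z$ stands for either $\bar G$ or $\partial Y$.

There is $\delta>0$ such that
\begin{gather}
\gro xz_v\ge\min\{\gro xy_v,\gro yz_v\}-\delta,\label{eq:hyp}\\
\left|\gro gz+\gro1z_g-\|g\|\right|\le\delta.\label{eq:sum}
\end{gather}
Inequality \eqref{eq:hyp} holds for points of $G\cup\partial Y$, and for points of $\bar G$ at most one of which is outside $G$. The left side of \eqref{eq:sum} vanishes if $z\in\bar G$. Moving the base point from $v$ to $v'$ changes a Gromov product by at most $\|v^{-1}v'\|$.

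As $G$ is not virtually cyclic, $h$ has four conjugates $h_1,\dots,h_4$ whose pairs of fixed points in $\partial Y$ are disjoint \cite[Proposition~6]{BF}. Hence there is $K$ with the following two properties.
\begin{itemize}
\item $\gro{h_i^m}{h_j^n}\le K$ for all $i\ne j$ and $m,n\in\Z$.
\item Given $m\in\Z$ and $z\in G\cup Z$, at most one index $i$ satisfies $\gro{h_i^m}z>K$.
\end{itemize}

\paragraph{Shadows.}
Let $t_0=K+\delta$ and $r_0=t_0+2\delta$. For $g\in G$ and $t\ge0$, put
\[
V_g(t)=\{z\in Z:\gro{g^{-1}}z\le t\},\qquad \mathcal O_g(t)=gV_g(t)=\{z\in Z:\gro1z_g\le t\},
\]
and $V_g=V_g(t_0)$. By \eqref{eq:sum} and \eqref{eq:hyp},
\begin{equation}\label{eq:shadow}
\gro gz\ge\|g\|-t-\delta\quad\text{and}\quad\gro z{z'}\ge\|g\|-t-2\delta\qquad\text{for } z,z'\in\mathcal O_g(t),
\end{equation}
the second inequality being for $Z=\partial Y$. If $A$ is $(t+2\delta)$-separated, then the shadows $\mathcal O_g(t)$, $g\in A$, are pairwise disjoint. Indeed, a common point of two of them would give $\gro g{g'}\ge\min\{\|g\|,\|g'\|\}-t-2\delta$. Note also that $A$ is $r$-separated if and only if $\gro1{g'}_g>r$ for all distinct $g,g'\in A$.

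\begin{lemm}\label{lem:spread}
There is a set $\Phi\subset G$ with three elements such that for all $g\in G$ and $z\in Z$, some $p\in\Phi$ satisfies $pz\in V_g$.
\end{lemm}

\begin{proof}
Let $\Phi=\{h_1^m,h_2^m,h_3^m\}$, where $m$ is so large that $\|p\|>2K+3\delta$ for all $p\in\Phi$. Some $p\in\Phi$ satisfies both $\gro{p^{-1}}z\le K$ and $\gro p{g^{-1}}\le K$. By \eqref{eq:sum}, $\gro p{pz}>K+2\delta$. So \eqref{eq:hyp} gives $\gro{g^{-1}}{pz}\le K+\delta$.
\end{proof}

Let $\ell=\max_{p\in\Phi}\|p\|$, $D_0=\max_{p\in\Phi}|p|$ and $c_0=e^{-\omega D_0}/3$. By the lemma, a Borel set $P\subset Z$ is covered by the three sets $p^{-1}V_g$. Hence every $s$-subconformal measure satisfies
\begin{equation}\label{eq:lower}
\nu(\Phi P\cap V_g)\ge\tfrac13e^{-sD_0}\nu(P)\qquad\text{for all } g\in G.
\end{equation}

\begin{lemm}[Kraft's inequality]\label{lem:kraft}
Every $r_0$-separated set has weight at most $1/c_0$.
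\end{lemm}

\begin{proof}
For $s>\omega$, the probability measure
\begin{equation}\label{eq:patterson}
\nu_s=\frac1{\mathcal P_G(s)}\sum_{g\in G}e^{-s|g|}\,\mathrm{Dirac}(g)
\end{equation}
on $\bar G$ is $s$-subconformal, by the triangle inequality. If $A$ is $r_0$-separated, then \eqref{eq:lower} gives
\[
1\ge\sum_{g\in A}\nu_s(gV_g)\ge\tfrac13e^{-sD_0}\sum_{g\in A}e^{-s|g|}.
\]
Let $s$ decrease to $\omega$.
\end{proof}

We will also use Lemma~\ref{lem:spread} with $z=h^n$. Put $t_1=t_0+\ell$. After a change of base point, the lemma says that
\begin{equation}\label{eq:mark}
\text{for all } a\in G \text{ and } n\ge1,\text{ there is } p\in\Phi \text{ with } \gro1{aph^n}_{ap}\le t_1.
\end{equation}

\section{Schottky sets}

\subsection{Sparse sets}
The \emph{level} of $g$ is the integer $\lfloor\|g\|\rfloor$. Let $L$ be a positive integer. A set $B\subset G$ is \emph{$L$-sparse} if its distinct levels differ by at least $L+1$, and its elements of any given level form an $L$-separated set.

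\begin{lemm}\label{lem:sparse}
For every $L$, the group $G$ is covered by finitely many right translates of $L$-sparse sets.
\end{lemm}

\begin{proof}
Let $t=2L+6t_1+4\delta+1$, and let $n$ be given by the WPD condition for $t$. By \eqref{eq:mark}, $G$ is covered by three right translates of
\[
B_0=\{bh^n: b\in G,\ \gro1{bh^n}_b\le t_1\}.
\]
So it suffices to split $B_0$ into finitely many $L$-sparse sets.

Join two distinct elements $g=bh^n$ and $g'=b'h^n$ of $B_0$ by an edge if they have the same level and $\gro g{g'}\ge\min\{\|g\|,\|g'\|\}-L$. In this case $\|g^{-1}g'\|\le2L+1$. Since $\|b\|=\|g\|-\|h^n\|+2\gro1g_b$, and similarly for $b'$, we have
\[
\big|\|b\|-\|b'\|\big|\le1+2t_1,\qquad \|b\|\le\|g\|+2t_1,\qquad \|b'\|\le\|g'\|+2t_1.
\]
Moreover $\gro bg\ge\|b\|-t_1$ and $\gro{b'}{g'}\ge\|b'\|-t_1$. Two applications of \eqref{eq:hyp} give
\[
\gro b{b'}\ge\min\{\|b\|,\|b'\|\}-2t_1-L-2\delta.
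\]
Thus $x=b^{-1}b'$ satisfies $\|x\|\le t$, and $\|h^{-n}xh^n\|=\|g^{-1}g'\|\le t$. There are finitely many such $x$, so our graph has bounded degree.

Color it with finitely many colors, adjacent vertices having different colors. Then split each color class according to the level modulo $L+1$. The resulting sets are $L$-sparse.
\end{proof}

Right translation by $f$ changes weights by a factor at most $e^{\omega|f|}$, and changes $\|g\|$ by at most $\|f\|$. So Lemmas~\ref{lem:kraft} and~\ref{lem:sparse} have the following consequence.

\begin{coro}\label{cor:finite}
For every $n$, the set $\{g\in G:\|g\|\le n\}$ has finite weight.
\end{coro}

\subsection{The extraction lemma}

\begin{prop}\label{prop:extract}
For every $r$, there are $c>0$ and a finite set $F\subset G$ with the following property. Every finite set $E\subset G$ contains a subset $E'$ with $\#E'\ge c\,\#E$ such that $E'f$ is $r$-separated for some $f\in F$.
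\end{prop}

\begin{proof}
Let $K_1=K+3\delta$, and fix an integer $M\ge K_1+1$. By Lemma~\ref{lem:sparse} it suffices to treat a finite $2M$-sparse set $B$. Choose $m$ such that the four elements $p_i=h_i^m$ satisfy $\|p_i\|\ge r+2K+K_1+\delta$.

For each $g\in B$ select three indices $i$ with $\gro{g^{-1}}{p_i}\le K$. The corresponding elements $gp_i$ are the \emph{children} of $g$. Two distinct children $x,x'$ of $g$ satisfy
\begin{equation}\label{eq:child}
\gro gx\ge\|g\|-K,\qquad \|x\|\ge\|g\|+r+K_1+\delta,\qquad \gro x{x'}\le\|g\|+K.
\end{equation}
An element $g'\in B$ \emph{blocks} the child $x$ of $g$ if its level is higher than that of $g$ and $\gro x{g'}\ge\|g\|+K_1$. Say that $g$ is \emph{full} if its three children are blocked.

\paragraph{Claim.} \emph{At most half of the elements of $B$ are full.}

Let $\Pi(t)$ be the largest cardinality of a subset of $B$ whose distinct elements have Gromov product less than $t$. The function $\Pi$ is non-decreasing and bounded by $\#B$. Let $B_n$ be the set of full elements of level $n$. We will prove that
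\begin{equation}\label{eq:telescope}
\Pi(n+M)\ge\Pi(n-M)+2\,\#B_n.
\end{equation}
The intervals $[n-M,n+M]$, where $n$ runs over the levels of $B$, are disjoint. So the claim follows by summing \eqref{eq:telescope}.

For $g\in B_n$, choose elements $g_1,g_2,g_3\in B$ blocking its three children. By \eqref{eq:child} and \eqref{eq:hyp},
\[
\gro g{g_i}\ge n-K-\delta,\qquad \gro{g_i}{g_j}\le\|g\|+K+2\delta<n+M\quad(i\ne j).
\]
If $g'\in B_n$ is distinct from $g$, then $\gro g{g'}<n+1-2M$. By \eqref{eq:hyp} again,
\[
\gro{g_i}{g'_j}<n+1-2M+2\delta<n+M.
\]

Let $Q\subset B$ realize $\Pi(n-M)$. For each $g\in B_n$, at most one $q\in Q$ satisfies $\gro qg\ge n-M+\delta$. Remove all such elements from $Q$; at most $\#B_n$ elements are lost. A remaining element $q$ satisfies
\[
\gro q{g_i}<n-M+2\delta<n+M\qquad\text{for all } g\in B_n \text{ and all } i.
\]

Now add all the $g_i$ to what remains of $Q$. Since $\gro{g_i}{g_i}=\|g_i\|>n+M$, the inequalities above show that these $3\,\#B_n$ elements are distinct and new. They also show that all products in the resulting set are less than $n+M$. This proves \eqref{eq:telescope} and the claim.

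\medskip
For each $g\in B$ that is not full, choose an unblocked child. Let $x,x'$ be the children chosen for $g\ne g'$, where $\|g\|\le\|g'\|$.
\begin{itemize}
\item If $g$ and $g'$ have the same level, then $\gro g{g'}<\|g\|-2M$. By \eqref{eq:child} and \eqref{eq:hyp}, $\gro x{x'}<\|g\|-2M+2\delta$.
\item Otherwise $\gro x{g'}<\|g\|+K_1$, because $x$ is not blocked, whereas $\gro{g'}{x'}>\|g\|+2M-K\ge\|g\|+K_1+\delta$. By \eqref{eq:hyp}, $\gro x{x'}<\|g\|+K_1+\delta$.
\end{itemize}
In both cases \eqref{eq:child} gives $\gro x{x'}<\min\{\|x\|,\|x'\|\}-r$. So the chosen children form an $r$-separated set. At least a quarter of them are obtained with the same $p_i$.
\end{proof}

\begin{coro}\label{cor:schottky}
For every $r$, there are $c>0$ and a finite set $F\subset G$ with the following property. Every finite set $E\subset G$ contains a subset $E'$ with $\#E'\ge c\,\#E$ such that $f'E'f$ is $r$-Schottky for some $f,f'\in F$.
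\end{coro}

\begin{proof}
Let $F_1$ be the set given by Proposition~\ref{prop:extract} for $r$, and put $r'=r+\max_{f\in F_1}\|f\|$. Apply the proposition first to $E$ with $r'$, and then with $r$ to the inverse of the resulting set. The second step multiplies a subset of an $r'$-separated set on the left by some $f'\in F_1^{-1}$. The result is still $r$-separated, since
\[
\gro1{f'g'}_{f'g}=\gro{f'^{-1}}{g'}_g\ge\gro1{g'}_g-\|f'\|.\qedhere
\]
\end{proof}

\subsection{Orbit growth}

\begin{prop}\label{prop:count}
We have $\omega>0$ and $N(R)=O(e^{\omega R})$. If $N(R)$ is not $o(e^{\omega R})$, then the action is recurrent.
\end{prop}

\begin{proof}
Fix $r\ge r_0$, and let $E$ be a subset of $\{g:|g|\le R\}$. Corollary~\ref{cor:schottky} gives an $r$-Schottky set $A\subset FEF$ with
\begin{equation}\label{eq:weight}
\wt(A)\ge c'e^{-\omega R}\,\#E,
\end{equation}
where $c'>0$ and $F$ only depend on $r$. Taking for $E$ the whole ball, Lemma~\ref{lem:kraft} gives $N(R)\le e^{\omega R}/(c_0c')$. As $G$ is infinite, $\omega>0$.

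Assume that $\limsup N(R)e^{-\omega R}>a>0$, and fix $k$. By Corollary~\ref{cor:finite} and dominated convergence,
\[
e^{-\omega R}\,\#\{g:|g|\le R,\ \|g\|\le k\}\longrightarrow0\qquad\text{as } R\to\infty.
\]
So for some $R$, the set $E=\{g:|g|\le R,\ \|g\|>k\}$ has at least $ae^{\omega R}$ elements. By \eqref{eq:weight}, the corresponding Schottky set $A_k$ has weight at least $c'a$. Since $F$ does not depend on $k$, we have $\min_{g\in A_k}\|g\|\to\infty$.
\end{proof}

\section{Subconformal measures at infinity}

\subsection{Existence}

\begin{prop}\label{prop:exist}
If the action is divergent, then $\partial Y$ carries a subconformal measure.
\end{prop}

\begin{proof}
Let $\nu$ be an accumulation point of the measures \eqref{eq:patterson} as $s\downarrow\omega$. It is a subconformal probability measure on $\bar G$. We claim that for every $T$ the closed set
\[
P_T=\{z\in\bar G:\gro xz\le T\text{ for all } x\in G\}
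\]
has measure zero.

Note that $\Phi P_T\subset P_{T+\ell}$. So every $z\in g(\Phi P_T\cap V_g)$ satisfies
\[
\|g\|-t_0-\delta\le\sup_{x\in G}\gro xz\le\|g\|+T+\ell.
\]
Let $B$ be $L$-sparse, where $L\ge T+\ell+r_0$. The sets $g(\Phi P_T\cap V_g)$, $g\in B$, are pairwise disjoint. For elements of different levels this follows from the last inequalities, and for elements of the same level it follows from separation. By \eqref{eq:lower}, we get $c_0\nu(P_T)\wt(B)\le1$. If $\nu(P_T)$ were positive, Lemma~\ref{lem:sparse} would give $\wt(G)<\infty$, contrary to divergence. This proves the claim.

Thus $\nu$ is carried by the points $z$ for which $\gro{x_n}z\to\infty$ along some sequence $(x_n)$ in $G$. By \eqref{eq:hyp}, such a sequence converges to a point of $\partial Y$, which only depends on $z$. The resulting map is continuous and equivariant. The image of $\nu$ is the required measure.
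\end{proof}

\subsection{Uniqueness}
From now on $Z=\partial Y$, the action is recurrent, and $\nu$ is a subconformal probability measure on $\partial Y$. A sequence $(A_k)$ of subsets of $G$ \emph{escapes} if $\min_{g\in A_k}\|g\|\to\infty$.

If $A$ is $(t+2\delta)$-separated, its shadows are disjoint. So for every Borel set $B\subset\partial Y$,
\begin{equation}\label{eq:domination}
\sum_{g\in A}e^{-\omega|g|}\,\nu\left(V_g(t)\cap g^{-1}B\right)\le\nu(B).
\end{equation}
In particular, if $A$ is $r_0$-separated, then the measure
\begin{equation}\label{eq:nuA}
\nu_A=\sum_{g\in A}e^{-\omega|g|}g_*\left(\nu|_{V_g}\right)\quad\text{satisfies}\quad\nu_A\le\nu\quad\text{and}\quad\nu_A(\partial Y)\ge c_0\wt(A).
\end{equation}

\begin{lemm}\label{lem:lusin}
Let $t\ge t_0$, and let $(A_k)$ be an escaping sequence of $(t+2\delta)$-separated sets. Let $\Theta$ be a Borel map from $\partial Y$ to a separable metric space of diameter at most $1$. Then
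\[
\sum_{g\in A_k}e^{-\omega|g|}\iint_{V_g(t)\times V_g(t)}d\left(\Theta(g\xi),\Theta(g\xi')\right)d\nu(\xi)\,d\nu(\xi')\longrightarrow0.
\]
\end{lemm}

\begin{proof}
Let $\epsilon>0$. By Lusin's theorem, $\Theta$ is uniformly continuous on a compact set $Q$ with $\nu(Q)\ge1-\epsilon$. By \eqref{eq:domination}, the pairs for which $g\xi\notin Q$ or $g\xi'\notin Q$ contribute at most $2\epsilon$. By \eqref{eq:shadow}, the diameter of $\mathcal O_g(t)$ tends to zero uniformly in $g\in A_k$. So for large $k$ the other pairs contribute at most $\epsilon\wt(A_k)$, which is at most $\epsilon/c_0$ by Lemma~\ref{lem:kraft}.
\end{proof}

\begin{prop}\label{prop:unique}
All subconformal measures on $\partial Y$ are equivalent. They are ergodic and have no atom.
\end{prop}

\begin{proof}
Let $(A_k)$ and $\kappa$ be given by Definition~\ref{def:rec} for $r_0$. Subconformal measures are quasi-invariant, and the restriction of such a measure to an invariant set of positive measure is subconformal.

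Suppose that an invariant Borel set $B$ satisfies $0<\nu(B)<1$. By \eqref{eq:lower},
\[
\nu(B\cap V_g)\ge c_0\nu(B)\qquad\text{and}\qquad\nu(V_g\setminus B)\ge c_0(1-\nu(B))
\]
for every $g$. For $\Theta=\mathbf 1_B$ and $t=t_0$, the sum in Lemma~\ref{lem:lusin} is then at least $\kappa c_0^2\nu(B)(1-\nu(B))$, a contradiction. So $\nu$ is ergodic.

If $\nu'$ is another subconformal measure, then $\nu+\nu'$ is subconformal, hence ergodic. As $\nu$ and $\nu'$ are quasi-invariant, both are equivalent to $\nu+\nu'$.

If $\nu$ has an atom, then it is carried by a single orbit. Choose a finite set $B$ with $\nu(\partial Y\setminus B)\le c_0\kappa/2$. Each point lies in at most one shadow of $A_k$, so
\[
\nu_{A_k}(B)\le\#B\cdot\max_{g\in A_k}e^{-\omega|g|}.
\]
This tends to zero, since the action is proper and $\omega>0$. It contradicts \eqref{eq:nuA}.
\end{proof}

\section{Double ergodicity}

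Let $f\colon\partial Y\times\partial Y\to(M,d)$ be an equivariant Borel map to a separable metric space on which $G$ acts by isometries. We may assume that $d\le1$. Our goal is to prove that $f$ is $\nu\otimes\nu$-essentially constant.

For $\eta\in\partial Y$ and $t\ge t_0$, put
\[
W_t(\eta)=\{\xi:\gro\xi\eta\le t\},\qquad \osc_t(\eta)=\iint_{W_t(\eta)\times W_t(\eta)}d\left(f(\xi,\eta),f(\xi',\eta)\right)d\nu(\xi)\,d\nu(\xi').
\]
Let $P_t=\{\osc_t=0\}$. It is the set of points $\eta$ such that $f(\cdot,\eta)$ is essentially constant on $W_t(\eta)$. The sets $P_t$ decrease as $t$ increases. Inclusions between them are understood up to null sets.

\begin{lemm}\label{lem:step1}
For every $t\ge t_0$, we have $\nu(P_t)>0$.
\end{lemm}

\begin{proof}
Let $(A_k)$ and $\kappa$ be given by Definition~\ref{def:rec} for $r=t+3\delta$. Let $g\in A_k$ and $\eta\in V_g$. If $k$ is large, \eqref{eq:shadow} gives $\gro g{g\eta}>t+\delta$. By \eqref{eq:hyp},
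\[
W_t(g\eta)\subset V_{g^{-1}}(t+\delta).
\]

Let $\Theta(\xi)=f(\xi,\cdot)$. This is a Borel map to the separable space $L^1(\nu;M)$, whose metric we denote by $d_1$. By equivariance,
\[
d\left(f(\xi,g\eta),f(\xi',g\eta)\right)=d\left(f(g^{-1}\xi,\eta),f(g^{-1}\xi',\eta)\right).
\]
Integrating over $\eta$ and summing over $g$, we obtain
\[
\int\osc_t\,d\nu_{A_k}\le\sum_{g\in A_k}e^{-\omega|g|}\iint_{V_{g^{-1}}(t+\delta)^2}d_1\left(\Theta(g^{-1}\xi),\Theta(g^{-1}\xi')\right)d\nu(\xi)\,d\nu(\xi').
\]
The right side tends to zero, by Lemma~\ref{lem:lusin} applied to the sets $A_k^{-1}$. By \eqref{eq:nuA}, it follows that $\nu\{\osc_t\le\epsilon\}\ge c_0\kappa$ for every $\epsilon>0$. Hence $\nu(P_t)\ge c_0\kappa$.
\end{proof}

The lower bound just obtained depends on $t$ through $\kappa$. The next lemma removes this dependence.

\begin{lemm}\label{lem:step2}
The set $\bigcap_tP_t$ has positive measure.
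\end{lemm}

\begin{proof}
Let $t_2=t_0+\delta$ and $P=P_{t_2+\ell}$. For $p\in\Phi$ we have $W_{t_2}(p\eta)\subset pW_{t_2+\ell}(\eta)$. Therefore $\Phi P\subset P_{t_2}$.

Let $g\in G$ and $\eta\in P_{t_2}\cap V_g$. By equivariance, $f(\cdot,g\eta)$ is essentially constant on $gW_{t_2}(\eta)$. A point $\xi$ outside this set satisfies $\gro\xi{g\eta}_g>t_0+\delta$, whereas $\gro1{g\eta}_g\le t_0$. By \eqref{eq:hyp}, $\gro1\xi_g\le t_2$. So $\xi$ and $g\eta$ both lie in $\mathcal O_g(t_2)$, and \eqref{eq:shadow} gives $\gro\xi{g\eta}\ge\|g\|-t_0-3\delta$. We have proved that
\[
g(\Phi P\cap V_g)\subset P_t\qquad\text{whenever } \|g\|>t+t_0+3\delta.
\]

Let $(A_k)$ and $\kappa$ be given by Definition~\ref{def:rec} for $r_0$. For any $t$ and large $k$, inequalities \eqref{eq:domination} and \eqref{eq:lower} give
\[
\nu(P_t)\ge\sum_{g\in A_k}e^{-\omega|g|}\nu(\Phi P\cap V_g)\ge\kappa c_0\nu(P).
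\]
The right side does not depend on $t$, and it is positive by Lemma~\ref{lem:step1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound and the transient case are Proposition~\ref{prop:count}. Assume that the action is recurrent. The sets $A_k$ leave every finite subset of $G$ and have weight at least $\kappa$, whence (r1). Propositions~\ref{prop:exist} and~\ref{prop:unique} give (r2).

Let $f$ be as above. Since $\nu$ has no atom, $f(\cdot,\eta)$ is essentially constant for every $\eta\in\bigcap_tP_t$. The set of all $\eta$ with this property is invariant. It has positive measure by Lemma~\ref{lem:step2}, so it has full measure. Exchanging the variables, we see that $f(\xi,\cdot)$ is essentially constant for almost every $\xi$. By Fubini's theorem, $f$ is essentially constant.

Finally, an ergodic action of a countable group on a non-atomic standard measure space is conservative. This proves (r3).
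\end{proof}

\section{Comparison with the Poincar\'e series}

\subsection{Contracting elements}
We say that the WPD element $h$ is \emph{taut} if for every $t$ there are $n\ge1$ and $C$ such that, for all $x,x'\in G$,
\[
\max\{\gro x{x'},\gro x{x'}_{h^n}\}\le t\quad\Longrightarrow\quad|x|+|x'|\le|x^{-1}x'|+C.
\]
In words, crossing a long segment of the axis of $h$ in $Y$ forces distances in $X$ to add up.

\begin{prop}\label{prop:taut}
If $h$ is taut and the action is divergent, then it is recurrent.
\end{prop}

\begin{proof}
We combine a second moment estimate, of the kind used by Sullivan \cite{Sul}, with a random selection. Fix $r$, let $t_3=t_1+\delta$, and apply tautness with $t=t_3+r+\delta$ to get $n$ and $C$. Call $g$ \emph{marked} if $\gro1g_{gh^{-n}}\le t_3$.

\emph{Additivity at marked elements.} Let $g$ be marked, let $b=gh^{-n}$, and suppose that $\gro1{g'}_g\le r$. Then $\gro bg\ge\|b\|-t_3$ and
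\[
\gro g{g'}\ge\|g\|-r\ge\|b\|-t_3-r.
\]
By \eqref{eq:hyp}, $\gro1{g'}_b\le t$. Tautness, applied to $x=b^{-1}$ and $x'=b^{-1}g'$, gives
\begin{equation}\label{eq:add}
|g|+|g^{-1}g'|\le|g'|+C',\qquad\text{where } C'=C+2|h^n|.
\end{equation}

\emph{Abundance of marked elements.} Let $a\in G$. Use \eqref{eq:mark} to choose $g_1=aph^n$, and then $p'\in\Phi$ such that $g_1^{-1}p'h^n$ is marked. Put $x=p'h^n$ and $g=x^{-1}g_1$, so that $g^{-1}$ is marked. If $\|a\|$ is large, then $\gro1x_{ap}>t_1+\delta$, and \eqref{eq:hyp} gives $\gro x{g_1}_{ap}\le t_3$. This says that $g$ is marked as well. The map $a\mapsto g$ is at most nine-to-one, and it changes $|\cdot|$ and $\|\cdot\|$ by a bounded amount.

Let $S(R)=\wt\{g:|g|\le R\}$. This quantity tends to infinity. By Proposition~\ref{prop:count}, $S(R+T)-S(R)$ is bounded for each fixed $T$. Given $k$, let $E$ be the set of all $g$ such that $|g|\le R$, $\|g\|\ge k$, and both $g$ and $g^{-1}$ are marked. By the previous paragraph and Corollary~\ref{cor:finite}, we have $\wt(E)\ge c_1S(R)$ for all large $R$, where $c_1>0$ does not depend on $k$.

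\emph{Selection.} For distinct $g,g'\in E$, say that $g$ \emph{obstructs} $g'$ if $\gro1{g'}_g\le r$ or $\gro1{g'^{-1}}_{g^{-1}}\le r$. By \eqref{eq:add}, for large $R$,
\[
\sum_{g\text{ obstructs }g'}e^{-\omega|g'|}\le2e^{\omega C'}S(R)S(R+C')\le c_2S(R)^2,
\]
where the sum runs over pairs and $c_2$ does not depend on $k$.

Select the elements of $E$ independently, each with probability $q=c_1/(2c_2S(R))$. Then discard every element that is obstructed by a selected one. What remains is $r$-Schottky. Its expected weight is at least
\[
qc_1S(R)-q^2c_2S(R)^2=\frac{c_1^2}{4c_2}.
\]
Some outcome has at least this weight, and we take it as $A_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}(1)]
Let $h$ be a contracting element, with axis $\mathcal A$ in $X$. We use the following facts from Bestvina--Bromberg--Fujiwara \cite[Theorems~A and~H]{BBF}. The translates of $\mathcal A$ can be assembled into a separable quasi-tree $Y$, on which $G$ acts and $h$ is a loxodromic WPD element. Each translate embeds in $Y$ as a convex quasi-line. The nearest-point projection of one translate onto another is the same in $X$ and in $Y$, up to a bounded error.

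Take $o$ and $y_0$ on the axis. Suppose that $\gro x{x'}$ and $\gro x{x'}_{h^n}$ are at most $t$. Up to an error that does not depend on $n$, the projections of $xy_0$ and $x'y_0$ onto the axis lie on either side of the segment from $y_0$ to $h^ny_0$. The same then holds in $X$ for $xo$ and $x'o$.

If $n$ is large, contraction forces a geodesic from $xo$ to $x'o$ to follow $\mathcal A$ between these two projections \cite[Section~2]{Cou2}. In particular it passes within a bounded distance of $o$. Thus $h$ is taut, and Proposition~\ref{prop:taut} shows that divergence implies recurrence. The converse is (r1).
\end{proof}

\subsection{A divergent action without uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:compare}(2)]
Let $G=\langle a\rangle*\langle b\rangle=\Z/3*\Z/3$, and let $Y$ be its Cayley graph for $\{a^{\pm1},b^{\pm1}\}$. Points of $G\cup\partial Y$ are reduced words. Such a word is determined by its first factor and by its sequence of signs. Let $S_0=0,S_1,S_2,\dots$ be the partial sums of the signs. Define the \emph{depth} $\Delta=-\inf_jS_j$ and, for a finite word, the \emph{range} $\rho=\max_jS_j-\min_jS_j$.

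\emph{The metric.} We have $\rho(g^{-1})=\rho(g)$. The reduced word for $gg'$ consists of a prefix of $g$, at most one letter, and a suffix of $g'$. Hence $\rho(gg')\le\rho(g)+\rho(g')+1$. As $\rho\ge1$ on non-trivial elements, the function
\[
|g|=\|g\|\log2+2\log(1+4\rho(g))
\]
is symmetric and subadditive. It defines a proper left-invariant metric on $X=G$.

There are $2^{n+1}$ words of length $n\ge1$, and their mean range is $O(\sqrt n)$. By Jensen's inequality, they contribute at least $c/n$ to $\mathcal P_G(1)$. Clearly $\mathcal P_G(s)$ converges for $s>1$. So $\omega=1$ and the action is divergent.

\emph{The first measure.} Let $\nu_1$ be the uniform measure on $\partial Y$. A generator adds a letter, deletes a letter or changes the first sign. Thus $\nu_1(gB)\ge2^{-\|g\|}\nu_1(B)$, and $\nu_1$ is subconformal. The simple random walk on $\Z$ is recurrent, so $\Delta=\infty$ almost everywhere for $\nu_1$.

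\emph{The second measure.} For $j\ge0$, let $\lambda_j$ give the cylinder of a word $u$ of length $n\ge1$ the mass
\[
2^{-n}\,(j+1+S_n(u))\,\mathbf 1_{\{\Delta(u)\le j\}}.
\]
These masses are consistent, because $x\mapsto j+1+x$ is harmonic on $\Z$ and vanishes at $-j-1$. The total mass of $\lambda_j$ is $2(j+1)$.

On cylinders of length $n$ and depth at most $j$, the difference $\lambda_{j+1}-\lambda_j$ is $2^{-n}$. The total of these differences tends to zero as $n\to\infty$. Hence $\lambda_j$ is the restriction of $\lambda_{j+1}$ to $\{\Delta\le j\}$. So $\lambda=\sup_j\lambda_j$ is carried by $\{\Delta<\infty\}$, and it gives mass $2$ to each set $\{\Delta=j\}$.

If the concatenation $uB$ is reduced, the defining formula gives $\lambda_j(uB)=2^{-n}\lambda_{j+S_n(u)}(B)$ for large $j$. Hence $\lambda(uB)=2^{-n}\lambda(B)$. As for $\nu_1$, it follows that $\lambda(gB)\ge2^{-\|g\|}\lambda(B)$ for all $g$ and $B$.

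Let $\nu_2=(1+\Delta)^{-2}\lambda$, which is a finite measure. Let $g\ne1$ and $\xi\in\partial Y$. To obtain $g\xi$ from $\xi$, one deletes a prefix of $g^{-1}$ and at most one letter, then adds at most one letter and a prefix of $g$. So
\[
\Delta(g\xi)\le\Delta(\xi)+2\rho(g)+2\le\Delta(\xi)+4\rho(g).
\]
Consequently $1+\Delta(g\xi)\le(1+\Delta(\xi))(1+4\rho(g))$, and $\nu_2(gB)\ge e^{-|g|}\nu_2(B)$. Thus $\nu_2$ is subconformal and singular with respect to $\nu_1$.
\end{proof}

\section{Arbitrary groups}\label{sec:arbitrary}

In this section $G$ is any infinite group acting properly and cocompactly on a proper geodesic space $X$.

\subsection{The spaces}
The horocompactification $\bar X$ is the closure of the set of cocycles
\[
b_z(x,y)=d(x,z)-d(y,z),\qquad z\in X,
\]
and $\partial X=\bar X\setminus X$. Its Borel $\sigma$-algebra is $\mathfrak B$. Two points of $\partial X$ are \emph{equivalent} if their difference is bounded, and $\mathfrak B^+$ consists of the Borel sets that are unions of equivalence classes. The double boundary $\partial^2X$ is the set of pairs for which
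\[
(\xi|\eta)=\tfrac12\sup_{z\in X}\left[\xi(o,z)+\eta(o,z)\right]
\]
is finite. Given an invariant $\omega$-conformal density with measure $\nu$ at $o$, its Bowen--Margulis current is the $G$-invariant measure $\mu=e^{2\omega(\xi|\eta)}\nu\otimes\nu$ on $\partial^2X$. See \cite{Cou2}.

Choose $D$ such that every point of $X$ is within distance $D$ of $Go$. Let $\Omega'$ be the space of pairs $u=(\gamma,(g_n)_{n\in\Z})$ such that $\gamma\colon\R\to X$ is $1$-Lipschitz, $g_n\in G$, $g_0=1$ and $d(\gamma(n),g_no)\le D$. It is compact and metrizable. The shift
\[
Tu=\left(g_1^{-1}\gamma(\cdot+1),(g_1^{-1}g_{n+1})_{n\in\Z}\right)
\]
is a homeomorphism. Let $\Omega\subset\Omega'$ be the closed invariant subset on which $\gamma$ is a geodesic line. On $\Omega$ we have $\big||g_n|-|n|\big|\le2D$. The Busemann cocycles at the two ends of $\gamma$ form a pair $(c_\gamma,c'_\gamma)\in\partial^2X$.

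\subsection{A measure of maximal entropy}
We write $H_m$ for the Shannon entropy of a random variable under a probability measure $m$.

\begin{lemm}\label{lem:mme}
There is an ergodic $T$-invariant probability measure $m$ on $\Omega$ such that $H_m(g_n)\ge\omega n$ for all $n\ge0$.
\end{lemm}

\begin{proof}
We follow Misiurewicz's proof of the variational principle \cite{Mis}. For each $g$ with $k\le|g|<k+1$, choose a point of $\Omega'$ whose path follows a geodesic from $o$ to $go$ on $[0,k]$ and is constant on each side of this interval. Let $m_k$ be the uniform average of the corresponding Dirac masses. The element $g_k$ determines $g$ up to a bounded number of choices. So $H_{m_k}(g_k)\ge(\omega-o(1))k$ along a subsequence.

Put $\bar m_k=\frac1k\sum_{j<k}T^j_*m_k$, and fix $n\ge1$. Write $g_k$ as a product of increments of length $n$, together with two shorter ones, in each of the $n$ possible ways. Subadditivity and concavity of the entropy give
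\[
H_{m_k}(g_k)\le\frac kn\,H_{\bar m_k}(g_n)+O_n(1).
\]
An accumulation point of $(\bar m_k)$ along the subsequence is invariant and carried by $\Omega$. It satisfies $H(g_n)\ge\omega n$ for all $n$.

On invariant measures, $H_m(g_n)$ is subadditive in $n$. So $\inf_nH_m(g_n)/n=\lim_nH_m(g_n)/n$ is an upper semi-continuous affine function of $m$. It attains its maximum at an extreme point, that is, at an ergodic measure.
\end{proof}

\subsection{Product structure}

\begin{proof}[Proof of Theorem~\ref{thm:arbitrary}]
Let $m$ be given by Lemma~\ref{lem:mme}, let $s>\omega$, and put $\epsilon=s-\omega$. Choose $u\in\Omega$ according to $m$. Independently, choose two integers $i,j\ge0$, each with the law $n\mapsto(1-e^{-\epsilon})e^{-\epsilon n}$. Set $x=g_{-i}$ and $y=g_j$.

\emph{The entropy estimate.} The geometric law satisfies $H(i)\ge-\log\epsilon+\epsilon\,\mathbb E(i)$. Given $(i,j)$, the element $x^{-1}y$ has the law of $g_{i+j}$. Hence
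\[
H(x,y\mid i,j)\ge\omega\,\mathbb E(i+j).
\]
Given $(x,y)$, the pair $(i,j)$ takes at most $(4D+1)^2$ values. Therefore
\[
H(x,y)\ge s\,\mathbb E(i+j)-2\log\epsilon-2\log(4D+1).
\]
Let $\nu_s$ be the measure \eqref{eq:patterson}, now regarded as a measure on $G$. The relative entropy of the law of $(x,y)$ with respect to $\nu_s\otimes\nu_s$ is
\begin{equation}\label{eq:KL}
s\,\mathbb E(|x|+|y|)+2\log\mathcal P_G(s)-H(x,y)\le2\log\left(\epsilon\mathcal P_G(s)\right)+4sD+2\log(4D+1).
\end{equation}
Relative entropy is non-negative, so \eqref{eq:KL} shows in particular that the action is divergent.

\emph{Passing to the limit.} Let $s\downarrow\omega$ along a sequence on which $\epsilon\mathcal P_G(s)$ is bounded. After extraction, the image of $\nu_s$ under $g\mapsto go$ converges in $\bar X$ to a measure $\nu$. By divergence, $\nu$ is carried by $\partial X$; it is the measure at $o$ of Patterson's $\omega$-conformal density. We may also assume that the law of $(u,xo,yo)$ converges to a measure $\hat m$ on $\Omega\times\bar X\times\bar X$. Denote the coordinates by $(u,\xi,\eta)$, and the law of $(\xi,\eta)$ by $\lambda$. These measures have three properties.

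\begin{enumerate}
\item $\lambda\ll\nu\otimes\nu$. Indeed, relative entropy does not increase under images and is jointly lower semi-continuous for weak convergence. By \eqref{eq:KL}, it is finite in the limit.

\item $\hat m$ is invariant under $\hat T(u,\xi,\eta)=(Tu,g_1^{-1}\xi,g_1^{-1}\eta)$. Before the limit, this continuous map amounts to replacing $(i,j)$ by $(i+1,j-1)$. That changes the law by $O(\epsilon)$ in total variation.

\item Almost surely, $\xi$ is equivalent to $c_\gamma$ and $\eta$ is equivalent to $c'_\gamma$. Indeed, $b_{yo}$ differs from $b_{\gamma(j)}$ by at most $2D$, and $j$ tends to infinity in probability. The law of $u$ is fixed, so by Lusin's theorem we may pass to the limit although $c'_\gamma$ is only Borel in $u$. We get $|\eta-c'_\gamma|\le2D$ on a countable dense subset of $X\times X$, hence everywhere. The argument for $\xi$ is the same.
\end{enumerate}

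\emph{Conclusion.} By (3), $\lambda$ is carried by $\partial^2X$. Let $E_0\subset\partial^2X$ be the set where its density with respect to $\nu\otimes\nu$ is positive, and let $E=GE_0$. Then $\mu(E)>0$.

Let $B\subset E$ be a Borel set with $\mu(B)>0$. Some translate $B'$ of $B$ satisfies $\lambda(B')>0$. Apply the Poincar\'e recurrence theorem to $\hat T$. For $\hat m$-almost every point with $(\xi,\eta)\in B'$, we have $g_n^{-1}(\xi,\eta)\in B'$ for infinitely many $n$. As $|g_n|\to\infty$, the set $B'$ is not wandering, and neither is $B$. So the action on $E$ is conservative.

Finally, let $B\in\mathfrak B^+\otimes\mathfrak B^+$ be such that $B\cap E$ is invariant. Replacing $B$ by $\bigcap_ggB$, we may assume that $B$ is invariant. The event $\{(c_\gamma,c'_\gamma)\in B\}$ is $T$-invariant, so its $m$-measure is $0$ or $1$. By (3), this measure equals $\lambda(B)$. Hence $B$ is null or conull in $E_0$, and therefore in $E$.
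\end{proof}

\end{document}
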